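\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\def\bB{{\mathbb B}}\def\bC{{\mathbb C}}\def\bD{{\mathbb D}}
\def\bT{{\mathbb T}}\def\bZ{{\mathbb Z}}
\def\cL{{\mathcal L}}\def\cO{{\mathcal O}}\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}\def\cG{{\mathcal G}}\def\cN{{\mathcal N}}
\def\eps{\varepsilon}\def\vr{\varrho}\def\si{\sigma}\def\bd{\partial}
\def\Om{\Omega}\def\ovr{\overline}\def\wt{\widetilde}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\def\dist{\operatorname{dist}}

\begin{document}
\title{Univalent inner mappings of the ball and their composition operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Riemann mapping theorem makes the unit disk $\bD$ a model for
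function theory on simply connected plane domains. The unit ball
$\bB\subset\bC^n$, $n\ge2$, is much more rigid. It is not
biholomorphic to the polydisk, and its proper self-mappings are
automorphisms (Alexander \cite{Ax}). The lack of a model led Poletsky
and Stessin \cite{PS} to define Hardy and Bergman spaces directly on
every hyperconvex domain and to compare them by composition operators.
Since integral norms ignore null sets, one may ask whether the
obstruction to a Riemann mapping survives when null sets are neglected,
both in the target and on the sphere.

We prove that for $n\ge3$ it does not. For a bounded domain
$\Om\subset\bC^n$ let $\cU(\Om)$ be the space of univalent, i.e.,
injective holomorphic, mappings $F:\bB\to\Om$, with the topology of
locally uniform convergence. It is a nonempty Baire space. We call $F$
{\it inner} if its radial limits $F^*$ lie in $\bd\Om$ almost
everywhere on $\bd\bB$.

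\begin{Theorem}\label{T:main}
Let $n\ge3$ and let $\Om$ be any bounded domain in $\bC^n$. There is an
inner biholomorphic mapping of $\bB$ onto a subset of $\Om$ of full
volume, and such mappings form a residual subset of $\cU(\Om)$. If
$\Om=\bD^n$, then for a residual set of mappings all $n$ components are
inner functions.
\end{Theorem}

In particular, the ball has a global coordinate system consisting of
inner functions, and it has univalent inner self-mappings which are not
automorphisms. Our method does not decide the case $n=2$.

The statement about volume, taken alone, is known. Forn\ae ss and Stout
\cite{FSt} filled any connected complex manifold, up to a null set, by
a polydisk, and Forn\ae ss and Stens\o nes \cite{FSe} did it with a
ball. The new part is the boundary behavior. Rudin conjectured in
\cite[Ch.~19]{Ru} that for $n\ge2$ inner functions are constant and
nonconstant inner self-mappings of $\bB$ are automorphisms.
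Aleksandrov \cite{Al} and L\o w \cite{Lo}, the latter following Hakim
and Sibony \cite{HS}, constructed inner functions and so disproved both
conjectures. There are even inner self-mappings preserving the measure
on the sphere (see \cite{To}). These constructions add up rapidly
oscillating functions and do not control the Jacobian. We know of no
earlier inner self-mapping of $\bB$, other than an automorphism, which
was shown to be even locally injective.

The paper is arranged as follows. Section \ref{S:br} collects the
tools, among them Poletsky's theorem on analytic disks. The main step,
Proposition \ref{P:move}, changes a univalent mapping very little on
compact sets and moves a fixed portion of its boundary values a long
way. As in \cite{HS} and \cite{Lo}, we start from many small peaks.
They split the level sets of the first coordinate into small
components. We move these components by shears (cf.\ \cite{RR}) which
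depend holomorphically on the first coordinate.

By the maximum principle such a shear is large only where the first
coordinate is very close to the edge of its range. For a fixed smooth
function this happens on a small set; compare \cite[Section 10]{PS}. So
in Section \ref{S:loc} we make the first coordinate almost inner on
each peak, keeping the Jacobian away from zero. The resulting mapping
need not be injective, and in Section \ref{S:sep} we pull its sheets
apart. This takes room, but much less than can be given to each peak in
the global construction of Section \ref{S:glob}. These motions need
level sets of dimension at least two, which explains the restriction on
$n$.

Theorem \ref{T:main} is deduced in Section \ref{S:inn}. In Section
\ref{S:co} we apply it to composition operators. Cima and Wogen
\cite{CW} found a univalent self-mapping of the ball whose composition
operator is unbounded on $H^2$. We find one whose composition operator
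maps no Hardy space $H^p$ into any $H^q$, $0<p,q<\infty$.

\section{Background results}\label{S:br}

Throughout, $n\ge3$ and $N=10n$. A constant is {\it absolute} if it
depends only on $n$.

\subsection{The Siegel domain}
We write points of $\bC^n$ as $Z=(x,w)$, where
$x=(x_1,x')\in\bC\times\bC^{n-2}$. Values of the first coordinate are
also denoted by $y$, and a vector is {\it vertical} if its first
coordinate is zero. Put
$$\vr(Z)=|x|^2-\im w,\qquad\|Z\|=\max\{|x|,|w|^{1/2}\},\qquad
H_\mu=\{\vr<\mu\}.$$
The Cayley transform identifies $H=H_0$ with $\bB$. On $\bd H$ we use
Lebesgue measure in $(x,\re w)$. For $z=(x,w)$ let
$$\cL_z(\wt x,\wt w)=(\wt x-x,\ \wt w-w-2i\,\ovr x\cdot(\wt x-x)).$$
These translations form a group, and $\vr(\cL_z\wt z)=\vr(\wt z)-\vr(z)$.
The function $d(z,\wt z)=\|\cL_z\wt z\|$ is a quasi-metric. It is
invariant under the translations and under unitary maps $U$ of $x$, and
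homogeneous under the dilations $D_r(x,w)=(rx,r^2w)$. A {\it
similarity of scale $r$ at} $\zeta\in\bd H$ is a map
$S=D_{1/r}U\cL_\zeta$.

\subsection{Charts}
Let $\cG$ be the group of automorphisms
$$X(x,w)=(Ax+b,\ cw+P(x)+p(x_1)),$$
where the first row of the matrix $A$ is $(*,0,\dots,0)$, $P$ is a
quadratic polynomial and $p$ is any polynomial. Let $\cN$ be the group
of maps
$$(x,w)\mapsto(x_1,\ x'+b(x_1),\ w+\lambda(x_1)\cdot x'+c(x_1))$$
with holomorphic coefficients. It is normalized by $\cG$.

A {\it $\delta$-chart} of a mapping $F$ at $\zeta$ is a pair $(X,S)$,
where $X\in\cG$ and $S$ is a similarity at $\zeta$, with the following
property: $g=XFS^{-1}$ is holomorphic for $\|Z\|\le1/\delta$, its first
$n-1$ components differ from $x$ by at most $\delta\|Z\|^2$, and the
last one differs from $w$ by at most $\delta\|Z\|^3$. In this case
$|\vr(g(Z))-\vr(Z)|\le C\delta\|Z\|^3$, and for $s\le c/\delta$ the
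image of $\{\|Z\|\le2s\}$ covers $\{\|Z\|\le s\}$.

The {\it tangential minor} of $F$ at $\zeta$ is
$\det(\bd f_j/\bd x_l(0))_{j,l<n}$, where $f=F\cL_\zeta^{-1}$.

\begin{Lemma}\label{L:nf}
Let $b\ge2$, let $f$ be holomorphic for $|Z|<1/b$ and let
$|f-f(0)|\le b$. Suppose that the Jacobian and the tangential minor of
$f$ at $0$ have modulus at least $1/b$. Then for $0<r<1$ there is a
$b^Cr$-chart of $f$ at $0$ of scale $r$ with
$X=D_{1/r}X^0(\,\cdot-f(0))$. Here $X^0\in\cG$ is quadratic and
independent of $r$, its first component is a positive multiple of
$x_1$, and the coefficients of $X^0$ and of its inverse are at most
$b^C$.
\end{Lemma}
\begin{proof}
After a unitary change of $x$ the first row of the matrix
$(\bd f_j/\bd x_l(0))_{j,l<n}$ is $(a,0,\dots,0)$ with $a>0$. Apply the
inverse matrix to the first $n-1$ components of $f-f(0)$; they become
$x+O(\|Z\|^2)$. Subtract from the last component a linear combination
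of them and normalize, so that its linear part is $w$. Then subtract a
quadratic form in them to remove the terms $x_jx_l$. Cauchy's estimates
bound all coefficients and remainders by powers of $b$. It remains to
dilate.
\end{proof}

\subsection{The $\ovr\bd$-equation}
\begin{Lemma}\label{L:dbar}
Let $0\le\mu\le1$ and let $\alpha$ be a smooth bounded
$\ovr\bd$-closed $(0,1)$-form on $H_\mu$ vanishing for $\|Z\|>R$. Then
$\ovr\bd u=\alpha$ has a solution with
$|u|\le C(R)\|\alpha\|_\infty(1+\|Z\|)^{-2N}$.
\end{Lemma}
\begin{proof}
Transfer $(w+2i)^N\alpha$ to the ball, use Henkin's uniform estimate
\cite{He}, and divide the solution by $(w+2i)^N$.
\end{proof}

\subsection{Analytic disks}
The first lemma is a quantitative form of the gluing of disks used in
\cite{Po} and \cite{BS}.

\begin{Lemma}\label{L:chain}
Let $\lambda\ge2$ and let $f_j:\bT^{j-1}\times\ovr\bD\to\bC^{n-1}$,
$1\le j\le q$, be $\lambda$-Lipschitz and holomorphic in the last
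variable. Suppose that $f_1$ is linear and
$f_j(\zeta,0)=f_{j-1}(\zeta)$. There is an integer
$E\le(q\lambda)^{Cq}$ such that for any
$\alpha_2,\dots,\alpha_q\in\bT$ there is a polynomial map $\gamma$ of
degree at most $E^q$ with the following properties:
\begin{enumerate}
\item $|\gamma(v)-f_1(v)|\le|v|^2/\lambda$ for $|v|\le1/2$;
\item for $|v|\le1$, $\gamma(v)$ is within $1/\lambda$ of $f_1(v)$ or
of a value of some $f_j$, $j\ge2$;
\item for $|v|=1$, $\gamma(v)$ is within $1/\lambda$ of $f_q(\zeta)$,
where $\zeta_1=v$ and $\zeta_j=\alpha_jv^{E^{j-1}}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $j\ge2$ approximate $f_j-f_{j-1}$ within $1/(4q\lambda)$ by its
Fej\'er mean $p_j$ of order $D=(q\lambda)^C$ in each variable. It
contains only positive powers of $\zeta_j$, and the moduli of its
coefficients add up to at most $\lambda(2D+1)^q$. Put
$\gamma=f_1+\sum p_j(\zeta)$ with $E=D^{Cq}$. All powers of $v$ in
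$p_j$ are at least $E^{j-1}/2$. This gives (1), and (3) is clear. For
(2), let $l$ be the first index with $|\zeta_l|<1-E^{-1/2}$, or $l=q$
if there is none. The terms with $j>l$ contain a factor at most
$e^{-\sqrt E/2}$. In the other terms we may replace
$\zeta_1,\dots,\zeta_{l-1}$ by their radial projections to $\bT$. The
total error is less than $1/(2\lambda)$.
\end{proof}

Poletsky's theorem \cite{Po} states that if $\phi$ is upper
semicontinuous on an open set $U\subset\bC^m$, then the infimum of the
means of $\phi\circ f$ over $\bT$, taken over analytic disks
$f:\ovr\bD\to U$ with $f(0)=z$, is a plurisubharmonic function of $z$.

We shall treat two cases together:
\begin{equation}\label{e:pair}
\Gamma=\bd\Om,\qquad\text{or}\qquad
\Om=\bD^n,\quad\Gamma=\{z\in\ovr\Om:|z_2|=1\}.
\end{equation}

\begin{Lemma}\label{L:pol}
Let $F$ be univalent near $\ovr\bB$ with $F(\ovr\bB)\subset\Om$, and
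let $\eps>0$. Every point of $\Om\setminus F(\ovr\bB)$ is the center of
a closed analytic disk in this set, with constant first coordinate,
which maps at least $3/4$ of $\bT$ into the $\eps$-neighborhood of
$\Gamma$.
\end{Lemma}
\begin{proof}
Let $U$ be a slice $\{y=\text{const}\}$ of $\Om\setminus F(\ovr\bB)$.
Let $\phi=-1$ on the $\eps$-neighborhood of $\Gamma$ and $\phi=0$
elsewhere, and let $u$ be the infimum in Poletsky's theorem. Near
$\bd\Om$ we have $u=-1$; in the case of the polydisk use disks parallel
to $e_2$. We must show that $u\equiv-1$.

Otherwise, for small $s>0$, a maximizing sequence $z_j$ of
$v=u+s|z|^2$ stays away from $\bd\Om$. Suppose that it tends to
$F(\bd\bB)$, and let $\psi=|F^{-1}|^2-1$. The zero set of the Levi
polynomial of $\psi$ at $z_j$ has positive dimension in the slice, and
near $z_j$ on this set $\psi\ge\psi(z_j)+c|z-z_j|^2$. By the maximum
principle on these sets there is another maximizing sequence, which
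stays away from $F(\ovr\bB)$. So $v$ attains its maximum in $U$, which
is impossible for a strictly plurisubharmonic function.
\end{proof}

\section{An almost inner coordinate}\label{S:loc}

Fix a large absolute constant $A_0$ and put $R=\sqrt{A_0}$,
$$h_0(w)=A_0(1-iw)^{-N},\qquad\Theta(Z)=Z+h_0(w)e_1,$$
$$V=\{\|Z\|<3R,\ \vr<1/4\},\qquad C_*=\{\|Z\|<R\}.$$
On $\ovr H\cap V$ we have $\re\Theta_1\le s+A_0(1+s^2)^{-N}$, where
$s=\sqrt{\im w}$, with equality only when $x=(s,0,\dots,0)$ and
$w=is^2$. So $\re\Theta_1$ has a unique maximum there, at a point of
$\bd H$ with $s$ close to $1/(2NA_0)$, and its Hessian along $\bd H$ is
negative definite at this point. The value $y_*$ of $\Theta_1$ at the
maximum lies in $[A_0,A_0+1]$. Hence for small $\kappa$ the part of
$\Theta(\ovr H\cap V)$ in $\{\re y\ge y_*-2\kappa\}$ is a convex set
cut off from a strictly convex hypersurface. We fix such a $\kappa$;
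one more upper bound for it, depending only on $A_0$, appears in
Section \ref{S:glob}.

Fix a small closed ball $Z_0\subset\bd H$ near the maximum on which
$|\Theta_1-y_*|<\kappa/200$ and the tangential minor
$1+2i\ovr x_1h_0'(w)$ does not vanish. Call a pair $(F_0,y_e)$ {\it
admissible} if $F_0$ is holomorphic on $V$, $|F_0-\Theta|<\eps_0$, and
$y_e-y_*\in[\kappa/200,\kappa/100]$. Here $\eps_0<\kappa/1000$ is so
small that on $\{\|Z\|\le2R,\ \vr\le1/8\}$ the map $F_0$ is injective,
$|\det F_0'|>3/4$, and the convexity and the two properties of $Z_0$
persist. Define the square
$$\Pi=\{y_e-t:\ 0<\re t<\kappa,\ |\im t|<\kappa\}.$$

For a large parameter $K$ put
$$B=\exp(K^{2/3}),\qquad L=\exp(K^{1/4}).$$
A {\it cap} is a $d$-ball centered on $\bd H$, and its {\it collar} is
the Euclidean $1/B$-neighborhood of its boundary.

\begin{Proposition}\label{P:loc}
If $K$ exceeds an absolute constant, then for every admissible pair
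there are a holomorphic map $G$ on $V'=\{\|Z\|<2R,\ \vr<1/B\}$,
finitely many caps $C_\si\subset C_*$, and polynomial maps
$\Phi_\si\in\cN$ with the following properties. Any two caps are nested
or disjoint, and all collars, including that of $C_*$, are disjoint.
Denote by $\Phi_z$ the composition of the $\Phi_\si$ with $z\in C_\si$,
where smaller caps act first.
\begin{enumerate}
\item $|G|\le B$ and $|\det G'|\ge1/2$. On the collar of $C_*$ we have
$|G-F_0|\le e^{-K}$. If $z\in\ovr H\cap C_*$, then either $G_1(z)$ lies
in $\Pi$ at distance at least $1/B$ from $\bd\Pi$, or $z$ lies in no
$C_\si$ and $|G(z)-F_0(z)|\le e^{-K}$.
\item $\re(y_e-G_1)\le L^{-2}$ on at least half of $Z_0$.
\item If $z\in V'$ is in the collar of $C_\si$, then
$|\Phi_\si-\mathrm{id}|\le e^{-K}$ on the ball of radius $1/B$ about
$G(z)$.
\item Let $z,\wt z\in\ovr H\cap C_*$ and let $\epsilon,\wt\epsilon$ be
vectors of length at most $e^{-K/2}$. Then
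$|\Phi_z(G(z)+\epsilon)|\le e^{\sqrt L}$, and
$$\Phi_z(G(z)+\epsilon)=\Phi_{\wt z}(G(\wt z)+\wt\epsilon)
\quad\Longrightarrow\quad|z-\wt z|\le e^{-K/4}.$$
\end{enumerate}
\end{Proposition}

In this section we construct $G$ and the caps and prove (1) and (2).
Absolute constants $R_0,M,p_0,C_1,C_2$ will be chosen in this order,
$p_0$ small and the others large. Put
$$k=[\sqrt K],\quad J=(\log K)^2,\quad\tau=K^{-C_2},\quad
\delta=K^{C_1}\tau,\quad\Lambda=e^\ell=\tau^{-10/p_0},\quad r_i=\tau^i.$$
In bounds $K^{\pm C}$ the exponent is independent of $C_2$, and
$\theta$ denotes any bound $K^C\tau$. We take $C_2$ so large that each
$\theta$ below is much smaller than each $K^{-C}$. Exponents $C'$ may
depend on $C_2$. Note that $K^{C'k}\ll B$ and $B^{C'}\ll e^{K/100}$. In
expressions such as $CM^j$ the constant is independent of $M$.

We need two auxiliary families. The set
$\{x\in\bZ[i]^{n-1},\ \re w\in\bZ\}$ is a lattice in the group $\bd H$.
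We translate the unit cube centered at $0$ by this lattice, apply
$D_{K^2r_i}$, and obtain a tiling of $\bd H$ by {\it cubes of level
$i$}. The part of such a cube within $d$-distance $\eps K^2r_i$ of its
boundary has relative measure $O(\eps)$.

Next, for $j=0,1,\dots$ in turn, choose a maximal family of circles of
radius $100^{-j}$ in the $y$-plane, subject to the condition that the
distance between any two chosen circles is at least the smaller radius.
For $r=100^{-j}$ every point is within $13r$ of the center of a chosen
circle of radius $r$. Indeed, at most one larger circle passes within
$40r$ of the point. So within $10r$ there is a point at distance $5r$
or more from all larger circles, and maximality applies there.

\subsection{The inductive step}
We construct maps $F_1,\dots,F_k$, with $F_i-F_0$ holomorphic on
$H_{r_i^2/4}$, and declare some cubes {\it active}. An active cube $Q$
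of level $i$ carries a $\delta$-chart $(X_Q,S_Q)$ of $F_{i-1}$ of scale
$r_i$ at its center. The first component of $X_Q$ is $(y-y_Q)/a_Q$, and
\begin{equation}\label{e:ind}
y_Q\in\Pi,\qquad0<a_Q\le K^{-4}\Delta_Q,\qquad\text{where }
\Delta_Q=\dist(y_Q,\bd\Pi).
\end{equation}
The active cubes of level $1$ are those contained in $Z_0$. Their
charts come from Lemma \ref{L:nf}.

Let $Q$ be active of level $i$. Take $r=100^{-j}$ in
$[20R_0a_Q,\,2000R_0a_Q)$. Consider the points $\si\in Q$ at
$d$-distance at least $K^{3/2}r_i$ from the boundary of $Q$ for which
the first coordinate $y_\si$ of $F_{i-1}(\si)$ is within $r/4$ of the
center $c_\si$ of a chosen circle of radius $r$. Choose among them a
maximal $M^{20}r_i$-separated set of {\it centers}, and write
$r_\si=r$. Put
$$\cL_\si=\cL_{S_Q\si},\quad S_\si=\cL_\si S_Q,\quad X_\si=\cL_\si X_Q,
\quad C_\si=\{\|S_\si z\|<R_0\}.$$
These are the caps of level $i$; we give $C_*$ level $0$. For
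$\|Z\|\le K^3$ we have $X_\si F_{i-1}S_\si^{-1}=\mathrm{id}+O(\theta)$,
and the same holds with $Q$ in place of $\si$. By the density of the
circles, the balls $\{\|S_\si z\|\le1/10\}$ cover an absolute portion
$2p_0$ of $Q$.

Define
$$h(w)=A\eta(w),\qquad A=\min\Big\{\Lambda,\frac{\Delta_Q}{8a_Q}\Big\}
\ge K^3,\qquad\eta(w)=e^{-\ell(\sqrt{1-iw}-1)}.$$
We have $|\eta|\le1$ on $\ovr H$ and $|\eta|\le\Lambda^{1-c\|Z\|}$ on
$H_{1/2}$. Write $h_\si(z)=h(w(S_\si z))$ and
$$E_Q(Z)=Z+\sum_{\si\in Q}h(w(\cL_\si Z))\,(\cL_\si')^{-1}e_1 .$$
In the coordinates $\cL_\si Z$ the term with index $\si$ produces the
shear $\Theta_h(Z)=Z+h(w)e_1$. We choose $R_0$ so that on $H_{1/2}$ the
terms with $\|\cL_\si Z\|\ge R_0/2$, and their derivatives, add up to
at most $\Lambda^{-11}$. Thus locally $E_Q$ is a perturbation of this
size of the identity or of one shear, whose inverse is
$\Lambda^3$-Lipschitz. Consequently, on $H_{1/3}$,
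\begin{equation}\label{e:bil}
\det E_Q'=1+O(\Lambda^{-7}),\qquad
|Z-\wt Z|\le\Lambda^4|E_QZ-E_Q\wt Z|\ \text{ if }d(Z,\wt Z)\le M^2 .
\end{equation}

Let $\chi_Q$ be a cutoff equal to $1$ within $d$-distance $Kr_i$ of the
centers in $Q$ and supported within $CKr_i$ of them. The supports for
different $Q$ are disjoint. The map
$$F_{i-1}+\sum_Q\chi_Q\,(X_Q^{-1}E_QX_QF_{i-1}-F_{i-1})$$
has $\ovr\bd$ of size $O(e^{-5K})$ on $H_{r_i^2/4}$, because the
coefficients of the charts will be at most $K^{C'k}$. We correct it by
Lemma \ref{L:dbar} and get $F_i$. Then
\begin{equation}\label{e:step}
X_QF_i=E_QX_QF_{i-1}+O(e^{-3K})
\end{equation}
within $d$-distance $K^{4/3}r_i$ of $Q$, and $F_i=F_{i-1}+O(e^{-3K})$
off the supports.

A cube $Q^+\subset Q$ of level $i+1$ with center $\zeta$ is {\it
regular} if for every center $\si\in Q$ the point $Z=S_\si\zeta$
satisfies $|\,\|Z\|-R_0|\ge1/K$ and, in case $\|Z\|\le M^2$,
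\begin{equation}\label{e:reg}
|x_2|\ge1/K,\qquad|1+2i\ovr x_1h'(w)|\ge(1+|h'(w)|)/K .
\end{equation}
It is {\it carried} by $C_\si$ if in addition $\zeta\in C_\si$ and
$|h_\si(\zeta)|\ge\sqrt M$.

\begin{Lemma}\label{L:next}
Regular cubes cover $Q$ except for a portion $O(1/K)$. At the center
$\zeta$ of a regular cube $Q^+$ the map $F_i$ has a $\delta$-chart of
scale $r_{i+1}$ satisfying \eqref{e:ind}. Moreover,
$\Delta_{Q^+}\ge\Delta_Q/2$ and
\begin{equation}\label{e:size}
K^{-C}\le\frac{a_{Q^+}}{\tau a_Q\max\{1,|\beta|\}}\le K^C .
\end{equation}
Here $\beta=h'(w_0)$ if $\zeta\in C_\si$ and
$X_\si F_{i-1}(\zeta)=(\xi_0,x_0',w_0)$, and $\beta=0$ if $\zeta$ is in
no cap of level $i$.
\end{Lemma}
\begin{proof}
On the orbit of a point under the rotations $x\mapsto e^{i\phi}x$ the
second inequality in \eqref{e:reg} fails on a portion
$O(1/(K|x_1|))$. This function is integrable, and the first claim
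follows.

If $|\beta|\le1$ we apply Lemma \ref{L:nf}, with $b=K^2$, directly to
the right side of \eqref{e:step}, translated to $\zeta$. Let
$|\beta|>1$. The inverse $\iota(u)$ of $w\mapsto(h(w)-h(w_0))/\beta$ is
holomorphic for $|u|\le c/\ell$, and $\iota'$ is close to $1$ there.
Its Taylor polynomial $p$ of the fixed degree $[20\ell/\log K]$
approximates it within $\Lambda^{-6}$ for $|u|\le K^{-1/2}$. Define
$Y\in\cG$ by
\begin{equation}\label{e:Y}
Y(x,w)=\big(u,\ x',\ \beta(w-p(u))\big),\qquad
u=\frac{x_1-\xi_0-h(w_0)}\beta .
\end{equation}
At the point $\Theta_h(\xi,x',w)$ we have
\begin{equation}\label{e:w}
w=\iota\big(u-(\xi-\xi_0)/\beta\big).
\end{equation}
So $Y\Theta_h$ is bounded by an absolute constant on the ball of radius
$C/K$ about $(\xi_0,x_0',w_0)$. Its Jacobian is $1$. The tangential
minor of $YX_\si F_iS_\si^{-1}$ at $S_\si\zeta$ is
$(1+2i\ovr x_1\beta)/\beta+O(\theta)$, which has modulus at least
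$1/(2K)$. Again Lemma \ref{L:nf} applies with $b=K^2$ and $r=\tau$.

This determines $C_1$ and gives \eqref{e:size}. Since
$|\beta|\le2\ell A$, we get $a_{Q^+}\le\theta\Delta_Q$. Finally,
\begin{equation}\label{e:y}
y_{Q^+}=y_Q+a_Qh_\si(\zeta)+O(\Delta_Q/K),\qquad
a_Q|h_\si(\zeta)|\le\Delta_Q/8,
\end{equation}
where the middle term is omitted outside the caps.
\end{proof}

A regular cube of level $i+1$ is declared active if $i<J$, or if it or
one of its ancestors of level greater than $i+1-J$ is carried. This
completes the induction, and we put $G=F_k$.

Each chart is a product of $O(k)$ elements of $\cG$ of bounded degree
with coefficients at most $K^{C'}$. By the form of $\cG$, its degree is
bounded and its coefficients, as well as those of its inverse, are at
most $K^{C'k}$. The number of caps and the maps $F_i$ obey the same
bound. By \eqref{e:bil} and \eqref{e:step}, $|\det F_i'|\ge1/2$ for
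$\vr<r_i^2/8$, $\|Z\|\le2R$. So the inverse function theorem applies to
all $F_i$ on balls of radius $1/B$, with Lipschitz constants at most
$B$. Regularity keeps the cubes away from the boundaries of larger
caps, which gives the claims about nesting and collars.

If $z\in\ovr H$ lies in the support of some $\chi_Q$, take the last
such level. Then $|G_1(z)-y_Q|\le\Delta_Q/2$, and
$\Delta_Q\ge c2^{-k}$. Off all supports $|G-F_0|\le e^{-K}$. This
proves (1).

\subsection{The distribution of the first coordinate}
\begin{Lemma}\label{L:walk}
The map $G$ has property {\rm(2)}.
\end{Lemma}
\begin{proof}
Choose a point at random in the active cubes of level $1$ and follow
the cubes containing it while they are active. The probability of
leaving the regular cubes is $O(k/K)$. Since $A\ge K^3$ and $\ell$ is a
fixed multiple of $\log K$, carried cubes cover a fixed portion $c$ of
every active cube. So the probability of stopping at a regular cube is
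at most $k(1-c)^{J-1}$. Both probabilities tend to $0$. We set all
increments equal to zero once there is no regular next cube.

Condition on an active cube $Q$ and drop the subscript. Integration in
$\re w$ shows that $\eta$ and $\eta^2$ have integral zero over $\bd H$,
while the integral of $|\eta|^2$ is at least $c\ell^{-n}$. The
contributions from outside a cap are negligible. The function
$\dist(\cdot,\bd\Pi)$ is concave on $\Pi$. Hence, by \eqref{e:y},
$$-\log(\Delta_{Q^+}/\Delta)\ge-\log(1+\re u)-C/K
\ge-\re u+c(\re u)^2-C/K,$$
where $u$ is $ah_\si(\zeta)/\Delta$ times a unimodular constant. So the
mean increment of $\log(1/\Delta)$ is at least
$c\ell^{-n}(aA/\Delta)^2-C/K$.

By \eqref{e:size} the increments of $\log a$ are at most $2\ell$ in
modulus. If $A=\Lambda$, then $|\beta|\ge\Lambda^{9/10}$ on a portion
$p_0$ of $Q$, and the mean increment of $\log a$ is at least
$0.9p_0\ell+2\log\tau\ge p_0\ell/2$. If $A<\Lambda$, then
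$aA/\Delta=1/8$. In both cases
$$\log(1/\Delta)+\ell^{-n-2}\log a$$
has bounded increments with mean at least $c\ell^{-n-1}$. By
Chebyshev's inequality for its martingale part, with probability
tending to $1$ we have $\log(1/\Delta)\ge K^{1/3}$ after $k$ steps.

It remains to see which side of $\Pi$ is approached. The harmonic
polynomial $\phi=\re(2t/\kappa-t^2/\kappa^2)$, $t=y_e-y$, is
nonnegative on $\Pi$ and at least $1$ on the three sides other than
$\re t=0$. Initially $\phi\le1/20$, and by \eqref{e:y} its mean
increments are $O(1/K)$. So at the end $\phi\ge1/2$ with probability at
most $1/8$. On a final cube $G_1$ varies by at most $\Delta/K$, and
$\exp(-K^{1/3})\ll L^{-2}$.
\end{proof}

\section{Separation of sheets}\label{S:sep}

Here we finish the proof of Proposition \ref{P:loc}. Call a point
$z\in H_{r_m^2/16}$ with $\|z\|\le3R/2$ {\it $(i,m)$-tame} if
$|h_\si(z)|\le M$ for all caps $C_\si\ni z$ of levels $i+1,\dots,m$.
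Note that in and near a cap of level $j$ the modulus of $h_\si$ changes
by a factor less than $2$ when the point moves by $d$-distance $r_j/K$.

\begin{Lemma}\label{L:tame}
If $z$ is $(i,m)$-tame, then for $i\le j\le m$ there is a point $z^j$
with $F_j(z^j)=F_m(z)$ and $d(z,z^j)\le CMr_{j+1}$. The map $F_m$ is
injective on the $(i,m)$-tame points of a cap of level $i$ enlarged by
the factor $3/2$.
\end{Lemma}
\begin{proof}
Put $z^m=z$ and descend. If $z^j$ is off the supports of level $j$, the
inverse function theorem gives $z^{j-1}$ within $e^{-K}$ of $z^j$.
Otherwise \eqref{e:step} applies. By tameness $E_Q$ moves the relevant
point by $d$-distance at most $CM$, and we invert
$X_QF_{j-1}S_Q^{-1}$.

Suppose that $F_m(z)=F_m(\wt z)$. The map $F_i$ is injective on the
doubled cap, by \eqref{e:bil}, \eqref{e:step} and the inverse function
theorem, or by admissibility if $i=0$. So $z^i=\wt z^{\,i}$. If
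$z^{j-1}=\wt z^{\,j-1}$, then $d(z^j,\wt z^{\,j})\le CMr_j$ and
$F_j(z^j)=F_j(\wt z^{\,j})$. These two points are within $2e^{-K}$ of
each other: by construction if both are off the supports, and by
\eqref{e:bil} otherwise. So they coincide.
\end{proof}

Let $\si$ be a center of level $i$ and let $Q_1\supset\dots\supset Q_i$
be the cubes containing it. The {\it root} of $\si$ is the smallest cap
carrying one of these cubes, or $C_*$ if there is none. Its level $i_0$
is at least $i-J$. We introduce a set to be moved and an obstacle:
\begin{align*}
\cP_\si&=\{G(z):\ z\in\ovr H\cap C_\si\text{ is $(i,k)$-tame},\
0.9r_\si\le|G_1(z)-c_\si|\le2r_\si\},\\
\cO_\si&=\{G(\wt z):\ \wt z\in\ovr H\text{ lies in the root but not in }
C_\si,\text{ and}\\
&\hspace{22mm}|h_{\si'}(\wt z)|\le M/2\text{ for all }
C_{\si'}\ni\wt z\text{ of level}>i_0\}.
\end{align*}

\begin{Lemma}\label{L:exit}
There are an integer $m_1\le\exp((\log K)^{C'})$ and vertical
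polynomial maps $\gamma_\si$, with $\gamma_\si(0)=0$ and with degree
and maximum on $\ovr\bD$ at most $m_1$, having the following property.
Put $N_\si(v)=X_\si^{-1}\circ(X_\si+\gamma_\si(v))$. For $|v|\le1$ the
sets $N_\si(v)\cP_\si$ and $\cO_\si$ are at distance at least $1/B$.
For $1-1/m_1\le|v|\le1$ the same is true for their projections to the
$x$-space.
\end{Lemma}
\begin{proof}
By Lemma \ref{L:tame}, $X_\si\cP_\si$ lies in the set
\begin{equation}\label{e:blob}
10R_0\le|x_1|\le CR_0,\qquad|x'|\le2R_0,\qquad|w|\le4R_0^2 .
\end{equation}
We work in the vertical hyperplane through $X_\si^{-1}(0)$. Call its
point {\it free} if, in the coordinates $X_\si$, the translate of
$\cP_\si$ by this point is at distance more than $3$ from $\cO_\si$. We
shall build a chain of disks as in Lemma \ref{L:chain} consisting of
free points. Write $X_j=X_{Q_j}$ and $R_1=1/(K\delta)$. In the
coordinates of a center put $\xi=x_1-h(w)$ and
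$$\vr^*=\vr\circ\Theta_h^{-1}=|\xi|^2+|x'|^2-\im w .$$

{\it The obstacle.} Let $i_0<j\le i$ and let
$Z=X_jG(\wt z)\in X_j\cO_\si$, $\|Z\|\le10R_1$. The chart gives a point
$z^*$ with $F_{j-1}(z^*)=G(\wt z)$ and $\|S_{Q_j}z^*\|\le20R_1$. For
$i_0\le l<j$ this point is within $r_l/K$ of the center of $Q_{l+1}$.
So it is $(i_0,j-1)$-tame, and $z^*=\wt z^{\,j-1}$ by Lemma
\ref{L:tame}. Since $\vr(\wt z)\le0$, that lemma and \eqref{e:step}
give:
\begin{enumerate}
\item[(a)] $\vr(Z)\le M^3+C\delta\|Z\|^3$;
\item[(b)] if $\|Z\|\le K^3$, then either $\vr(Z)\le\theta$, or $\wt z$
is in a cap of level $j$ and $Z$ is within $d$-distance $CM$ of its
center;
\item[(c)] if $Z$ is within $d$-distance $M^{10}$ of a center in $Q_j$,
then $\vr^*\le\theta$ at $Z$ in the coordinates of this center.
\end{enumerate}

{\it The size of $\cP_\si$.} For $i_0<j<i$ the map $X_jX_{j+1}^{-1}$ is
$D_\tau$ followed by quadratic elements of $\cG$ with coefficients at
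most $K^C$ and possibly by $Y^{-1}$ with $|\beta|\le K$. On our
hyperplane $|u|\le\theta$, by Lemma \ref{L:tame} applied to $\si$, so
$p$ is $2$-Lipschitz there. Hence a perturbation of size $\eps$ in $x$
and $\eps(1+|x|)$ in $w$ is transformed into one of the same kind, with
$\theta\eps$ in place of $\eps$. It follows that a bounded perturbation
in the coordinates $X_\si$ has size $\theta$ in $x$ and
$\theta(1+|x|)$ in $w$ in all coordinates $X_j$, $i_0<j<i$. The same
holds in the coordinates \eqref{e:Y} used for $Q_{i_0+1}$, or in the
original coordinates if $i_0=0$.

{\it The first disk.} The {\it tangent disk} at $Z$ is
$Z+s(e_2+2i\ovr x_2e_n)$, $|s|\le R_1$. On it $\vr=\vr(Z)+|s|^2$. Call
a point {\it $j$-terminal} if its coordinates $X_j$ satisfy
$\|Z\|\le2R_1$ and $\vr\ge R_1^2$. We start with the tangent disk at
$0$ in the coordinates $X_\si$. Its boundary is $i$-terminal. Near the
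translates of \eqref{e:blob} along it we have $\vr\ge1+|x_2|^2$. By (a)
a point of the obstacle there has $|x_2|\le M^2$, and this contradicts
(b), since $\wt z\notin C_\si$. So the disk is free.

Now let $i_0\le j<i$ and let $\zeta$ be the center of $Q_{j+1}$. A
$(j+1)$-terminal point is $P=F_j(z^*)$, where
$d(\zeta,z^*)\le CK^{-C_1-1}r_j$ and $\vr(z^*)\ge K^{-C}r_j^2$. We
attach further disks to $P$. There are four cases, depending only on
$j$.

{\it Case 1: $j>i_0$ and $\|S_{\si'}\zeta\|>M^2$ for all centers
$\si'\in Q_j$.} In the coordinates $X_j$ we have $\vr(P)\ge K^{-C}$.
The tangent disk at $P$ is free, by (b) for $|s|\le M^{7/4}$ and by (a)
for the other $s$. Its boundary is $j$-terminal.

{\it Case 2: $j>i_0$ and $\|S_{\si'}\zeta\|\le M^2$ for a center
$\si'\in Q_j$.} We use the coordinates $X_{\si'}$ and mark the values
at $P$ by the superscript $0$. We have $|h(w^0)|\le M$,
$\vr^*(P)\ge K^{-C}$, and $|x_2^0|\ge1/(2K)$ by \eqref{e:reg}. Keep
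$x_1,x_3,\dots,x_{n-1}$ fixed and define $x_2$ as a function of $w$ by
\begin{equation}\label{e:curve}
w-w^0=2i\big(\,\ovr{\xi^0}(\xi-\xi^0)+\ovr{x_2^0}(x_2-x_2^0)\big).
\end{equation}
On this curve $\vr^*=\vr^*(P)+|\xi-\xi^0|^2+|x_2-x_2^0|^2$. Put
$\omega=\sqrt{1-iw}$ and define $\omega_1\in(1,2)$ by
$Ae^{-\ell(\omega_1-1)}=M^3$. Let $\omega$ run over the disk
$|\omega-\omega_1-K|\le K$. It contains $\omega^0$ at distance at least
$1/\ell$ from its boundary, and $|h|\le M^3$ on it. This gives a disk
centered at $P$.

Call a point {\it high} if $\vr\ge M^4$ and $\|Z\|\le K^4$. By (a),
high points and their tangent disks are free. The points of our disk
with $|x_2-x_2^0|\le M^4$ have $|w|\le CM^6$ and are free by (c). The
other points are high, since $\vr\ge\vr^*-4M^6$. In particular, the
boundary points with $|w|\ge M^7$ are high.

At a boundary point with $|w|\le2M^7$ we have
$\re\omega=\omega_1+O(1/K)$. Therefore $|\xi|\ge M^3/3$ and
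$\im w\le10-|w|$. On the line through it parallel to $e_2$ we get
$\vr^*\ge1$. The points of this line with $|x_2|\le M^4$ are free by
(c), and those with $M^4\le|x_2|\le K^3$ are high. If $|w|\ge M^7$, all
these points are high. So we attach disks parallel to $e_2$, whose
radius is a Lipschitz function of $|w|$ equal to $K^2$ for $|w|\le M^7$
and to $0$ for $|w|\ge2M^7$. They are free and have high boundaries.
Then we attach tangent disks and arrive at $j$-terminal points.

{\it Case 3: $j=i_0>0$.} In the coordinates of the root, the obstacle
satisfies $\vr^*\le\theta$ and $|x'|\le2R_0$, by Lemma \ref{L:tame}.
Since $Q_{j+1}$ is carried, $|\beta|\ge c\ell\sqrt M/R_0$. So for
$|u|\le\theta$ formula \eqref{e:w} defines $w$ for all $|\xi|\le10R_0$.
On this set $(u,x',\xi)$ and the coordinates \eqref{e:Y} are
$K$-Lipschitz functions of each other. Hence the points with
$|\xi|\le5R_0$, $|x'|\le K^4$ and $\vr^*\ge K^{-C}$ are free. We follow
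the curve \eqref{e:curve} over $|\xi|\le5R_0$. To its boundary points
we attach disks of radius $K^3$ parallel to $e_2$, on which
$\vr^*\ge1$.

{\it Case 4: $j=i_0=0$.} By Lemma \ref{L:tame} the part of the obstacle
over $\Pi$ is within $\theta$ of the convex set described before
Proposition \ref{P:loc}. Take the supporting hyperplane of this set at
$F_0(z^*+i\vr(z^*)e_n)$. The point $P$ lies beyond it at distance at
least $K^{-C}$. Since the tangential minor is bounded below, the
hyperplane contains a complex direction $e_2+\lambda e_n$ with
$|\lambda|\le C$. The disk of radius $K$ through $P$ in this direction
is free.

The chain has at most $3J+3$ steps. Each family of disks is
$K^{C'}$-Lipschitz in its own coordinates, and passage to $X_\si$ costs
a factor $K^{C'J}$. So Lemma \ref{L:chain} applies with
$\lambda=\exp((\log K)^{C'})$ and gives $\gamma_\si$. At the end of the
chain $|x_2|\ge K/2$ in the coordinates of the root, whereas $x_2$ is
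bounded on the obstacle. This persists for $|v|\ge1-1/m_1$ if $m_1$
exceeds the Lipschitz constant of $\gamma_\si$. Finally, the
$x$-components of the charts depend only on $x$, and all charts have
coefficients at most $K^{C'k}\ll B$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{P:loc}]
We first arrange that nearby caps are moved for different values of
$y$. Call two caps {\it neighbors} if both lie in a cap whose level is
within $J$ of the level of each. The number of neighbors of a cap and
the ratios of the radii $r_\si$ of neighbors are at most $K^{C'J}$,
which is less than $D=\exp((\log K)^4)$. Choose integers
$1\le j_\si\le D$ which differ for neighbors, and put
$$v_\si(y)=\Big(\frac{y-c_\si}{r_\si(1+2j_\si D^{-4})}\Big)^m,\qquad
m=\lceil2KD^4\rceil .$$
The annuli $\{e^{-K}<|v_\si|\le1\}$ of neighbors are disjoint. This
follows from $j_\si\ne j_{\si'}$ if the two circles coincide, and from
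the separation of the circles otherwise. Let $m_2=\lceil Km_1\rceil$.
On the hyperplane with first coordinate $y$ define
$$\Phi_\si=N_\si(v_\si(y))+v_\si(y)^{m_2}b_\si .$$
Here the $b_\si$ are independent random vertical vectors, uniformly
distributed in the ball of radius $B^5$ about $B^{10}e_n$.

On the collar of $C_\si$ we have $|G_1-c_\si|\le r_\si/2$ by Lemma
\ref{L:tame}, and (3) follows. The degrees of all the maps are at most
$\exp((\log K)^{C'})=L^{o(1)}$, and $\log B=L^{o(1)}$. This gives the
bound $e^{\sqrt L}$ in (4).

Suppose that the equality in (4) holds, and let $y$ be the common first
coordinate. Cancel the caps containing both points. Let $I$ and $\wt I$
be the remaining chains of caps of $z$ and $\wt z$, and let $\Phi_I$
and $\Phi_{\wt I}$ be the corresponding compositions, regarded as
affine maps of the vertical variables. Let $\nu$ be the maximum of
$|v_\si(y)|$ over $I\cup\wt I$.

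Assume that $\nu=|v_\si(y)|>1$. The linear parts of our compositions
are unipotent and independent of the vectors $b$. They and their
inverses have norm at most $B\nu^{m_1}$. So
$|\Phi_I(0)-\Phi_{\wt I}(0)|\le4B^2\nu^{m_1}$. This difference equals
$\pm v_\si^{m_2}{\mathcal A}(y)b_\si+q(y)$, where $\mathcal A$ is one
of these linear parts and the polynomial $q$ does not depend on
$b_\si$. Hence $b_\si$ is within $4B^3$ of the image of the rational
map $\mp v_\si^{-m_2}{\mathcal A}^{-1}q$. This image is a point or lies
in an algebraic curve of degree at most $L$. Such a curve has area
$O(Ls^2)$ in a ball of radius $s$, and area at least $\pi\eps^2$ in an
$\eps$-ball centered on it. So its $\eps$-neighborhood fills a portion
$O(L(\eps/s)^{2n-4})$ of the ball. As $n\ge3$, our event has
probability $O(LB^{-4})$. There are at most $B$ triples
$(I,\wt I,\si)$. We fix the vectors $b_\si$ so that none of these
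events occurs. Then $\nu\le1$.

If $z$ is $(j,k)$-tame and lies in a cap $C_\si$ of level $j$, with
$\si\in Q$, then Lemma \ref{L:tame} shows that each of the numbers
\begin{equation}\label{e:two}
|h_\si(z)|,\qquad|y-y_\si|/a_Q
\end{equation}
is at most twice the other plus $6R_0$. Since $\nu\le1$, descending
induction on the level gives $|h_\si(z)|\le CR_0$ for $\si\in I$, and
likewise for $\wt z$. If $\nu\le e^{-K}$, or if both chains are empty,
then $|G(z)-G(\wt z)|\le3e^{-K/2}$. After moving $\wt z$ by less than
$e^{-K/4}$ the values become equal. Lemma \ref{L:tame}, applied to the
smallest common cap, then gives the conclusion of (4).

It remains to exclude that $e^{-K}<|v_\si(y)|\le1$ for some $\si$, say
$\si\in I$. The root of $\si$ is not in $I$, because its function $h$
has modulus at least $\sqrt M/2$ at $z$, unless the root is $C_*$. So
the root contains both points. The same is true for any other such cap
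in $I\cup\wt I$, which would therefore be a neighbor of $C_\si$. Hence
$|v_{\si'}(y)|\le e^{-K}$ for all other $\si'\in I\cup\wt I$, and their
effect is $O(e^{-K/2})$.

Clearly $G(z)\in\cP_\si$. A common cap $C_{\si'}$ smaller than the root
has $|h_{\si'}(z)|\le2\sqrt M$. Using \eqref{e:two} for $z$ and then
for $\wt z$, again from the smallest cap upwards, we get
$|h_{\si'}(\wt z)|\le M/2$. So $G(\wt z)\in\cO_\si$. Put $v=v_\si(y)$.
If $|v|^{m_2}\le e^{-K}$, the term with $b_\si$ is negligible, and we
contradict the first statement of Lemma \ref{L:exit}. If
$e^{-K}<|v|^{m_2}\le B^{-7}$, then $|v|\ge1-1/m_1$ and this term
changes $x$ by at most $B^{-2}$, which contradicts the second
statement. If $|v|^{m_2}>B^{-7}$, it changes $w$ by at least $B^3/2$,
while all other terms are $O(B)$.
\end{proof}

\section{Moving the boundary values}\label{S:glob}

\begin{Proposition}\label{P:move}
Let $(\Om,\Gamma)$ be as in \eqref{e:pair} and let $F$ be univalent
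near $\ovr\bB$ with $F(\ovr\bB)\subset\Om$. Then $F$ is a limit in
$\cU(\Om)$ of mappings $\wt F$ such that
$$\int_{\bd\bB}|\wt F^*-F|^2\ge c\int_{\bd\bB}\dist(F,\Gamma)^2,$$
where $c>0$ is an absolute constant.
\end{Proposition}

We regard $F$ as a mapping of $H$. The proof uses large absolute
constants $M_1,M_2$, a small absolute constant $\kappa_0$, a small
number $r$ depending on $F$, and finally $K\to\infty$. We put
$$\rho=e^{-L},\qquad W=\lceil e^{\sqrt L}\rceil .$$

\subsection{Patches and their disks}
The tangential minor of $F$ vanishes exactly where $e_n$ is complex
tangent to $F(\bd\bB)$. This is a real analytic condition which fails
where $\re F_n$ is maximal, so it defines a null set. Take a compact
set $E\subset\bd H$ which avoids this set and carries half of the
integral of $\dist(F,\Gamma)^2$. By Lemma \ref{L:nf}, at each $p\in E$
there is an $O(r)$-chart $(X_p,S_p)$ of $F$ whose first component is
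$(y-F_1(p))/r$. Its scale is $s(p)r$, with $s$ positive and continuous.
Choose a maximal set of points $p\in E$ whose $d$-balls of radii
$M_2s(p)r$ are disjoint, and number them by positive integers $j(p)$.
The {\it patch} of $p$ is $X_p^{-1}\{\|Z\|\le2\}$. For small $r$ the
patches are disjoint and lie in $\Om$.

In the coordinates $X_p$ consider the disks
$$f_1=\zeta_1e_2,\qquad
f_2=f_1+(r_0/r)\zeta_2\,(e_2+2i\ovr\zeta_1e_n),$$
where $r_0$ is small and independent of $r$. Within $1/100$ of the
values of $f_2$, and of those of $f_1$ with $|\zeta_1|\ge1/2$, we have
$\vr\ge\|Z\|^2/10>0$. For $\|Z\|\le3r_0/r$ the set $F(\ovr\bB)$
satisfies $\vr\le\|Z\|^2/100$, and the other patches satisfy
$\vr\le C+\|Z\|^2/100$ and $\|Z\|\ge M_2/C$. So for large $M_2$ these
neighborhoods meet none of these sets.

In the original coordinates, the points $f_2(\bT^2)$ lie in a compact
subset of $\Om\setminus F(\ovr\bB)$ which does not depend on $r$, and
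their dependence on $\zeta_1$ is $O(r)$. Apply Lemma \ref{L:pol} with
$\eps=\dist(F(\ovr\bB),\Gamma)/10$. By compactness, small translates of
finitely many disks serve all these points and stay at a distance
independent of $r$ from $F(\ovr\bB)\cup\bd\Om$. Divide the circle of
$\zeta_2$ into arcs, use one disk over each arc, and shrink its
parameter to $0$ near the ends of the arc. This gives a Lipschitz
family $f_3$ which maps at least half of $\bT^3$ into the
$2\eps$-neighborhood of $\Gamma$.

Lemma \ref{L:chain}, with $\lambda\ge200$, now gives a vertical
polynomial $\gamma_p$. For small $r$ it has the following property:
\begin{enumerate}
\item[($*$)] if $1/2\le|T|\le1$, the closed ball of radius $1/200$
about $\gamma_p(T)$ is mapped by $X_p^{-1}$ into
$\Om\setminus F(\ovr\bB)$, off the other patches.
\end{enumerate}
All estimates are uniform in $\alpha_2,\alpha_3$, which will be chosen
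at the end.

\subsection{Peaks}
The {\it sites} of the patch of $p$ are the points $q=(x_q,w_q)$ of the
hypersurface $X_pF(\bd H)$ such that $\|q\|\le\kappa_0$ and
$$x_{q,1}+F_1(p)/r\in M_1\rho\,\bZ[i],\quad
x_q'\in M_1\rho\,\bZ[i]^{n-2},\quad\re w_q\in(M_1\rho)^2\bZ .$$
Let $w-w_q=\lambda_q\cdot(x-x_q)$ be the complex tangent plane at $q$.
Let $X_q$ be $X_p$ followed by
$D_{1/\rho}(x-x_q,\ w-w_q-\lambda_q\cdot(x-x_q))$. Let $S_q$ be $S_p$
followed by the translation taking the preimage of $q$ to $0$ and by
$D_{1/\rho}$.

On bounded sets $X_pFS_p^{-1}$ is within $\eps_1$ of the identity in
$C^2$, where $\eps_1\to0$ as $r\to0$. Hence for $\|Z\|\le10/\rho$ the
map $X_qFS_q^{-1}$ differs from the identity by $O(\eps_1\|Z\|)$ in $x$
and by $O(\eps_1\|Z\|^2)$ in $w$. For two sites of one patch,
\begin{equation}\label{e:slope}
|\lambda_q-\lambda_{\wt q}|+|\im(w_q-w_{\wt q})|\le
C\eps_1|\re(w_q-w_{\wt q})|+C|x_q-x_{\wt q}| .
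\end{equation}
We now fix $r$ so that $\eps_1$ is less than a small absolute constant.
Define
$$P(z)=z+\sum_qh_0(w(S_qz))\,(S_q')^{-1}e_1 .$$
In the coordinates $S_q$, translated to $z$, the term with index $q$ is
$O((1+\|S_qz\|)^{1-2N})$. The sites are $cM_1$-separated on this scale,
and the influence of one patch on another tends to zero with $\rho$.
So $P$ moves points by a bounded distance in these coordinates, and
locally it is within $O(1/M_1)$ in $C^1$ of $\Theta$ or of the
identity. For large $M_1$ it follows that $P$ is injective on $\ovr H$
and locally bi-Lipschitz in these coordinates. Outside the {\it peaks}
$S_q^{-1}(C_*)$ it is close to the identity. Moreover, the pairs
$$\big(X_qFPS_q^{-1},\ y_e\big),\qquad y_e=y_*+\kappa/150+10j(p)/L,$$
are admissible. We apply Proposition \ref{P:loc} to each of them and
obtain maps $G_q$, caps and maps $\Phi_\si$.

Next we define the motion of a whole peak. Let $t$ be $y_e$ minus the
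first component of $X_q$, and put $T=e^{-Lt}$. On a peak we shall have
$\re t>0$ and $|t|\le3A_0$. Two functions of $t$ will provide the room
required in Proposition \ref{P:loc}(4). The first is
$$\phi(t)=\Big(\frac{10\kappa}{t+2\kappa}\Big)^{\lceil4\sqrt L\rceil}.$$
For $\re t\ge0$ we have $|\phi|\le W^7$. Also $|\phi|\le W^{-2}$ if
$|t|\ge20\kappa$, and $|\phi|\ge W^3$ if $y_e-t\in\Pi$. The second is
$\psi(t)=\rho^{1/2}T^2\pi(t)$, where $\pi$ is the Taylor polynomial of
$e^{2Lt}$ of degree $\lceil\eps_2L\rceil$. Take $\eps_2$ with
$(6eA_0/\eps_2)^{\eps_2}\le e^{1/20}$, and assume that
$\kappa\le\eps_2/1000$. Then for $\re t\ge0$
$$|\psi|\le\rho^{2/5}|T|^2\ \text{ if }|t|\le3A_0,\qquad
\psi=\rho^{1/2}(1+o(1))\ \text{ if }|t|\le20\kappa .$$

Let $n_q\in[0,W)$ be the residue of $\re w_q/(M_1\rho)^2$ modulo $W$.
Number the residue classes of $\bZ[i]^{n-2}$ modulo $W^9$
consecutively, and let $m_q$ be the number of the class of
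$x_q'/(M_1\rho)$. Define $\Psi_q\in\cN$, in the coordinates $X_p$, as
the translation by
\begin{equation}\label{e:flight}
\big(T+\rho n_q\phi(t)\big)(e_2+\lambda_{q,2}e_n)+im_q\psi(t)e_n
+\big(\gamma_p(T)-Te_2\big).
\end{equation}
If $\re t\ge10$, then $\Psi_q$ is within $O(1/W)\ll e^{-K}$ of the
identity in the coordinates $X_q$. This is the case on the collar of
the peak, where $\re t\ge A_0/2$.

\subsection{Gluing}
The boundaries of all peaks and caps cut $H$ into pieces. On each piece
consider the map $\Psi\circ G$. Outside the peaks $G=FP$ and
$\Psi=\mathrm{id}$. In a peak $G=X_q^{-1}G_qS_q$ and
$\Psi=\Psi_qX_q^{-1}\Phi_{S_qz}X_q$. We look for corrections
$\epsilon$, holomorphic on each piece together with its collars, such
that the maps $\Psi(G+\epsilon)$ agree. On a collar this means that
\begin{equation}\label{e:jump}
\epsilon_{\rm out}-\epsilon_{\rm in}=G_{\rm in}-G_{\rm out}
+(\Psi_{\rm out}^{-1}\Psi_{\rm in}-\mathrm{id})
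(G_{\rm in}+\epsilon_{\rm in}).
\end{equation}
The maps in $\cN$ are unipotent with respect to the three blocks
$x_1,x',w$. So each block of the right side involves only the preceding
blocks of $\epsilon$, and \eqref{e:jump} is a sequence of three
additive Cousin problems.

Let $J_q$ be the differential of $X_q$ at $X_q^{-1}(0)$; it is block
triangular. We seek $\epsilon=\sum J_q^{-1}\epsilon_q$, where
$\epsilon_q$ jumps only across the collars belonging to the peak of
$q$. By Proposition \ref{P:loc}(1),(3) these jumps are at most
$B^Ce^{-K}$, provided that the blocks already found are at most
$e^{-K/2}$ in the coordinates $X_q$. Cutoffs across the collars and
Lemma \ref{L:dbar} give solutions on $H_\mu$, $\mu=c(F,r)\rho^2/B$,
with
$$|\epsilon_q(z)|\le B^Ce^{-K}(1+\|S_qz\|)^{-2N}.$$
The complex tangent planes of $F(\bd H)$ vary in a Lipschitz way. So
for $z$ in the peak of $\wt q$ we have
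$\|J_{\wt q}J_q^{-1}\|\le C(F,r)(1+\|S_qz\|)$. Summing over $q$ we
obtain the required bound for each block in turn.

We have constructed a map $\wt F$ holomorphic near $\ovr H$. In the
peak of $q$,
\begin{equation}\label{e:inpeak}
\wt F(z)=\Psi_qX_q^{-1}(Z^0),\qquad
Z^0=\Phi_{S_qz}(G_q(S_qz)+\epsilon),\qquad|\epsilon|\le e^{-K/2}.
\end{equation}
By Proposition \ref{P:loc}, here $\re t>0$ and $|Z^0|\le W$. If
$y_e-t\notin\Pi$, then $Z^0$ is within $2e^{-K/2}$ of $X_qFP(z)$, and
so it is bounded by $2A_0$.

Call $z$ {\it lifted} if it lies in a peak and
$\re Z^0_1>y_*-10$. For all other points the same summation gives
\begin{equation}\label{e:body}
\wt F(z)=F(z^\sharp),\qquad|D_{1/\rho}\cL_{P(z)}z^\sharp|\le e^{-K/3}.
\end{equation}
Near infinity we use here that $\epsilon=O(\rho^N\|z\|^{-2N})$, while
the derivative of $F^{-1}$ at $F(z)$ is $O(\|z\|^4)$. Thus
$\wt F\to F$ locally uniformly as $K\to\infty$.

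The image of a lifted point with $|T|\le1/2$ lies in its patch. If
$|T|\ge1/2$, its coordinates $X_p$ are within $C\kappa_0+C\eps_1<1/200$
of $\gamma_p(T)$, and ($*$) applies. Hence $\wt F(H)\subset\Om$.

\subsection{Injectivity}
By Cauchy's estimates for the corrections, $\wt F$ is injective on sets
of diameter $e^{-K/5}$ in the scaled coordinates. Together with
Proposition \ref{P:loc}(4) this shows that $\wt F$ is injective on each
peak. Together with \eqref{e:body} and the properties of $P$ it shows
that $\wt F$ is injective on the set of points which are not lifted.

Suppose that $\wt F(z)=\wt F(\wt z)$, where $z$ is a lifted point in
the peak of $q$ and $\wt z$ is not in this peak.

Assume first that $\wt z$ is in no peak. By ($*$) and \eqref{e:body},
$|T|\le1/2$. Put $Z=X_q\wt F(z)$. We have $|x_1|\ge A_0/2$, and we
claim that $|w|\le|x|^2/10$. Indeed, if $|t|\ge20\kappa$, then
\eqref{e:flight} and Lemma \ref{L:chain}(1) give
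$$|x|^2\ge\frac{A_0^2}5+\frac{|T|^2}{3\rho^2},\qquad
|w|\le3A_0+\frac{|T|^2}{50\rho^2}.$$
If $|t|\le20\kappa$, the same bounds hold because $|T|/\rho$ exceeds
any power of $W$. On the other hand, \eqref{e:body} for $\wt z$ gives
$\vr(Z)\le2+C\eps_1\|Z\|^2$. This is a contradiction.

So $\wt z$ is in the peak of a site $\wt q\ne q$. In the original
coordinates, the first coordinates of all sites belong to one lattice,
whose step is much larger than the range of $\wt F_1$ on a peak. So
they are equal for $q$ and $\wt q$, and $\wt z$ is lifted too. If the
patches are different, the two values of $|T|$ are less than $1$ and
differ by a factor at least $e^{10}$. So one of the two images lies in
its patch, and the other lies in its own patch or is governed by ($*$).
They cannot be equal.

Thus the patch is the same, $t$ is the same, and the last term of
\eqref{e:flight} cancels. Put $\alpha=\re(w_q-w_{\wt q})$.

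Let $x_q'\ne x_{\wt q}'$. If $|t|\ge20\kappa$, the $x'$-coordinates of
the two images differ, since $Z^0$ is bounded and $M_1$ is large. If
$|t|\le20\kappa$, their equality forces
$|x_q'-x_{\wt q}'|\le CW^8\rho$, and so $m_q\ne m_{\wt q}$. By
\eqref{e:slope} the last coordinates then differ by
$$\alpha(1+O(\eps_1))+i(m_q-m_{\wt q})\rho^{1/2}(1+o(1))+O(W^9\rho),$$
which is not zero because $\alpha$ is real.

Let $x_q=x_{\wt q}$. Then $\alpha$ is a nonzero multiple of
$(M_1\rho)^2$, and equality of the images gives
$$|\alpha|\le2\rho^2(|Z^0|+|\wt Z^0|).$$
If $y_e-t\notin\Pi$, this is impossible for large $M_1$. If
$y_e-t\in\Pi$, it shows that $n_q\ne n_{\wt q}$. Then the second
coordinates differ by at least $\rho(W^3-2W)>0$. So $\wt F$ is
univalent.

\subsection{The integral estimate}
By Proposition \ref{P:loc}(2), $|T|\ge1-2/L$ on an absolute portion of
the boundary points of every peak. For each $p$ these points fill an
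absolute portion of the $d$-ball of radius $s(p)r$ about $p$. The first
component of $\wt F$ does not depend on $\gamma_p$. So we may average
over $\alpha_2,\alpha_3$ in Lemma \ref{L:chain}(3) and choose them so
that at least half of these points are mapped into the
$3\eps$-neighborhood of $\Gamma$. At such points
$|\wt F-F|\ge\dist(F(p),\Gamma)/2$. The balls of radii $CM_2s(p)r$
cover $E$, and for small $r$ the density of the spherical measure and
the function $\dist(F,\Gamma)$ are nearly constant on each of them.
Summation over $p$ completes the proof of Proposition \ref{P:move}.
\qed

\section{Univalent inner mappings}\label{S:inn}

For each $s<1$, the maps which are univalent near $s\ovr\bB$ and send
$s\ovr\bB$ into $\Om$ form an open subset of the Fr\'echet space of
holomorphic maps $\bB\to\bC^n$. So $\cU(\Om)$ is a $G_\delta$ set and a
Baire space.

Iteration of Lemma 2.4 of Forn\ae ss and Stens\o nes \cite{FSe} gives
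the following. If $U$ is a bounded domain, $F\in\cU(U)$, $s<1$ and
$\eps>0$, then there is $G\in\cU(U)$ whose image contains $F(s\bB)$ and
omits from $U$ a set of volume less than $\eps$. We need a version with
approximation.

\begin{Lemma}\label{L:vol}
The mappings whose image has full volume in $\Om$ are residual in
$\cU(\Om)$.
\end{Lemma}
\begin{proof}
The volume of the image is $\int|\det F'|^2$, which is lower
semicontinuous. So it suffices to approximate any $F\in\cU(\Om)$ by
mappings omitting little volume. Let $s<s'<s''<1$. Join $F(s'\bB)$ to
$\Om\setminus F(s''\ovr\bB)$ by the image of the $\eps$-neighborhood of
a radius of $\bB$, and call the resulting domain $U_\eps$. There is
$G_\eps\in\cU(U_\eps)$ which covers $F(s\bB)$ and omits from $U_\eps$ a
volume less than $\eps$. We may assume that $G_\eps(0)=F(0)$.

Along a sequence $\eps\to0$ the maps $G_\eps$ converge to a map $G$.
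The Schwarz lemma for $G_\eps^{-1}\circ F$ on $s\bB$ shows that $G'(0)$
is invertible, so $G$ is univalent. Its image is open and connected,
and meets $F(s''\bB\setminus s'\ovr\bB)$ in at most an arc, hence not
at all. So $F^{-1}\circ G$ is a self-mapping of $\bB$ fixing $0$, and
the inverse of its derivative at $0$ has norm at most $1/s$. By
Cartan's theorem, along a sequence $s\to1$ these self-mappings tend to
a unitary map $U$. Thus suitable maps $G_\eps\circ U^{-1}$ tend to $F$,
and the volume they omit from $\Om$ tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The Hardy norm $\|F\|_{H^2}$ is finite and lower semicontinuous on
$\cU(\Om)$, so its points of continuity are residual. Let $F$ be one of
them. If $F_j\to F$ in $\cU(\Om)$, then $F_j\to F$ weakly in $H^2$ and
the norms converge. Hence $F_j\to F$ in $H^2$.

Apply Proposition \ref{P:move} to the dilations $F_s(z)=F(sz)$, and
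choose $\wt F_s$ so close to $F_s$ that $\wt F_s\to F$ in $\cU(\Om)$ as
$s\to1$. Then
$$c\int_{\bd\bB}\dist(F^*,\Gamma)^2
=\lim_{s\to1}c\int_{\bd\bB}\dist(F_s,\Gamma)^2
\le\lim_{s\to1}\|\wt F_s-F_s\|_{H^2}^2=0 .$$
With $\Gamma=\bd\Om$ this says that $F$ is inner. For the polydisk the
second choice in \eqref{e:pair} shows that the second component of $F$
is an inner function, and by symmetry so are all the others. Lemma
\ref{L:vol} completes the proof.
\end{proof}

\section{Application to composition operators}\label{S:co}

We write $C_Fg=g\circ F$. The Hardy spaces of the ball below are the
classical ones, which are also the spaces of \cite{PS} for the
exhaustion $\log|z|$.

\begin{Corollary}\label{C:coord}
For $n\ge3$ there are inner functions $f_1,\dots,f_n$ on $\bB$,
vanishing at $0$, such that $(f_1,\dots,f_n)$ is biholomorphic onto a
subset of $\bD^n$ of full volume. In particular, $f_j$ has no critical
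points, its level sets are biholomorphic to open subsets of
$\bD^{n-1}$, and $C_{f_j}:H^p(\bD)\to H^p(\bB)$ is an isometry for
every $p>0$.
\end{Corollary}
\begin{proof}
Compose a mapping from Theorem \ref{T:main} with an automorphism of
$\bD^n$. The positive powers of $f_j^*$ have mean zero, so $f_j^*$ is
uniformly distributed on $\bT$. This gives the isometry on polynomials,
and hence on $H^p(\bD)$.
\end{proof}

Inner self-mappings with unbounded composition operators were found by
Cima, Stanton and Wogen \cite{CSW}. The next corollary shows that
univalence of the symbol does not prevent even the complete loss of
Hardy estimates.

\begin{Corollary}\label{C:comp}
For $n\ge3$ there is a univalent inner mapping $F:\bB\to\bB$, not an
automorphism, such that $C_F$ does not map $H^p(\bB)$ into $H^q(\bB)$
for any $p,q\in(0,\infty)$.
\end{Corollary}
\begin{proof}
Let $F=n^{-1/2}(f_1,\dots,f_n)$, with $f_j$ from Corollary
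\ref{C:coord}, and let $g=n^{n/2}z_1\cdots z_n$. Since $|g|<1$ almost
everywhere on the sphere, $g^m\to0$ in $H^p$. But $g^m\circ F$ is inner
and has norm $1$ in $H^q$. The closed graph theorem finishes the proof.
\end{proof}

\end{document}
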